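\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bound}{\partial\tilde M}
\newcommand{\curv}{\mathcal{K}}
\DeclareMathOperator{\sgn}{sgn}

\title{Joinings of the horocycle flows of higher genus compact surfaces with no conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ergodic invariant measures of every finite product of horocyclic flows of compact oriented higher genus surfaces without conjugate points, each flow having its uniformly expanding parametrization on the quotient by the strips. As in Ratner's theorem in constant curvature, they are products of measures carried by common finite covers. It follows that a nonpositively curved surface is determined up to scale by the measurable isomorphism class of its horocyclic flow. In contrast, Ratner's equidistribution theorem fails as soon as the curvature vanishes along a geodesic. The proof replaces polynomial divergence by a lower bound on the dimension of the fibers of a joining.
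\end{abstract}

\section{Introduction}

M. Ratner proved that an ergodic joining of the horocyclic flows of two hyperbolic surfaces of finite area is either the product measure or is carried by a common finite cover \cite{Ratner83}, and that every measurable isomorphism is algebraic \cite{Ratner82}. J. Feldman and D. Ornstein extended the rigidity of isomorphisms to compact surfaces of variable negative curvature \cite{FO}. These works depend on a uniform control of the way in which nearby horocycles separate. In this article we classify the joinings for all compact higher genus surfaces without conjugate points, where such a control is not available.

A \emph{surface} will mean a compact connected oriented $C^\infty$ Riemannian surface of genus at least two without conjugate points, rescaled so that its geodesic flow has topological entropy $1$. Write $M=\tilde M/\Gamma$. Collapsing each strip of biasymptotic geodesics to a single orbit turns $T^1\tilde M$ into a space $\tilde X$, and $T^1M$ into a compact space $X=\tilde X/\Gamma$. These spaces carry the geodesic flow $g_t$ and a continuous horocyclic flow $h_s$ with $g_th_s=h_{e^ts}g_t$. Both flows preserve the image $\mu$ of the measure of maximal entropy. The definitions are recalled in Section \ref{geometry}.

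Given surfaces $M_1,\dots,M_m$, consider a subgroup $\Gamma_0$ of finite index in $\Gamma_1$ and, for each $i$, a real number $u_i$ and a homeomorphism $\Phi_i:\tilde X_1\to\tilde X_i$ which commutes with $g_t$ and $h_s$ and conjugates $\Gamma_0$ to a subgroup of finite index of $\Gamma_i$. The image of the normalized lift of $\mu_1$ by the map
\[
\tilde X_1/\Gamma_0\longrightarrow X_1\times\dots\times X_m,\qquad x\longmapsto (h_{u_1}\Phi_1x,\dots,h_{u_m}\Phi_mx),
\]
will be called a \emph{block measure}. For $m=1$ it is $\mu_1$.

\begin{theoremalpha}\label{A}
Let $M_1,\dots,M_n$ be surfaces and let $\lambda$ be a Borel probability measure on $X_1\times\dots\times X_n$ which is invariant and ergodic for $h_s\times\dots\times h_s$. Then there is a partition of $\{1,\dots,n\}$ such that $\lambda$ is a product of block measures, one for each part.
\end{theoremalpha}

\begin{theoremalpha}\label{B}
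Let $M_1$ and $M_2$ be surfaces.
\begin{enumerate}
\item Every measurable isomorphism from $(X_1,\mu_1,h_s)$ to $(X_2,\mu_2,h_s)$ agrees almost everywhere with $h_u\Phi$, where $u\in\R$ and $\Phi$ is a homeomorphism commuting with $g_t$ and $h_s$. If one exists, the surfaces have the same marked length spectrum for suitable markings.
\item Assume that $M_1$ has nonpositive curvature. The two flows are isomorphic if and only if there is an orientation preserving isometry between $M_1$ and $M_2$. They are disjoint if and only if there is no such isometry between finite covers.
\end{enumerate}
\end{theoremalpha}

The surfaces may contain flat cylinders, and their Green bundles may be discontinuous. We know of no earlier result of this kind for a surface whose geodesic flow is not Anosov, and this is the case at which the article is aimed. In negative curvature, besides \cite{FO}, the closest works are those of C. Dong, A. Kanigowski and D. Wei on disjointness from unipotent flows \cite{DKW} and of A. Kanigowski, K. Vinhage and D. Wei on Kakutani equivalence \cite{KVW}.

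In constant curvature every orbit of $h_s\times h_s$ equidistributes \cite{Ratner91}. This part of Ratner's theory does not survive.

\begin{theoremalpha}\label{C}
Assume that the curvature of $M$ vanishes along some complete geodesic. For a residual set of points of $X\times X$, the forward empirical measures of $h_s\times h_s$ accumulate both at $\mu\times\mu$ and at a measure giving mass at least $1/2$ to the diagonal.
\end{theoremalpha}

The hypothesis holds for every nonpositively curved surface whose geodesic flow is not Anosov \cite{Eberlein73}.

Our starting point is an idea of S. Burniol Clotet \cite{Burniol}. The uniformly expanding parametrization used by B. Marcus \cite{Marcus} need not exist on $T^1M$, but the Patterson--Sullivan measure provides one on the quotient by the strips. That quotient was introduced by K. Gelfert and R. Ruggiero \cite{GR}; see also \cite{Mamani}. Burniol Clotet used the parametrization to prove unique ergodicity when the Green bundles are continuous. We use it to renormalize the relative motion of two horocycles. The time lag between them is then a convex or concave function, whose second derivative is given by the Liouville measure.

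Ratner's method, which we follow in outline, needs this lag to stay of order one during a definite proportion of the elapsed time. Near a flat geodesic the Liouville measure concentrates and the graph of the lag can have a sharp corner; this is the source of Theorem \ref{C}. We show, by an estimate in the style of Pesin theory \cite{Pesin}, that corners occur only at a set of scales of small density. The fibers of a joining could still branch only at those scales. But then they would have small dimension, whereas convexity and discreteness force nonatomic fibers to have dimension bounded below. Working at a set of good scales of large density is familiar from the work of A. Eskin and M. Mirzakhani \cite{EM}.

Section \ref{geometry} describes the quotient and computes the lag. Section \ref{returns} bounds the time that two horocycles spend together, and Section \ref{scales} shows that most scales are regular. In Section \ref{fibers} we deduce that a nontrivial joining has finite fibers. Theorems \ref{A} and \ref{B} are proved in Section \ref{classification}, and Theorem \ref{C} in Section \ref{nongeneric}.

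\section{Geometry of the quotient by the strips}\label{geometry}

\subsection{The three flows}

We use the following facts from \cite{Eberlein72} and \cite[\S2]{CKW}. The boundary $\bound$ is a circle, oriented by $M$. Two points of $\tilde M$ are joined by a unique geodesic. A point of $\tilde M$ is joined to a point of $\bound$ by a unique ray, which depends continuously on both. Two distinct points of $\bound$ are joined by at least one geodesic, and the geodesics whose endpoints form a compact set of distinct pairs all meet a fixed compact set. Fix $o\in\tilde M$. A \emph{horofunction} centered at $\xi\in\bound$ is a function
\[
q\longmapsto \lim_{z\to\xi}\big(d(q,z)-d(o,z)\big)+\text{const}.
\]
It is $C^1$ and depends continuously on $\xi$ and on the constant.

For horofunctions $a,b$ with distinct centers, put $[a,b]=\min(a+b)$. The minimum is attained exactly on the geodesics joining the centers, and it is continuous in $(a,b)$. Let
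\[
\tilde X=\{(a,b):[a,b]=0\},\qquad g_t(a,b)=(a-t,b+t).
\]
The centers of $a$ and $b$ are the \emph{endpoints} $x_-$ and $x_+$ of $x=(a,b)$. Together with $a(o)$, they identify $\tilde X$ with $\partial^2\tilde M\times\R$, where $\partial^2\tilde M$ is the set of distinct pairs. To $v\in T^1\tilde M$ we associate the horofunctions centered at its backward and forward endpoints which vanish at its base point. This defines a proper continuous surjection $\chi:T^1\tilde M\to\tilde X$ commuting with $\Gamma$ and $g_t$. Its fibers are the intersections of a stable and an unstable horocycle, so $\tilde X$ is the quotient by the strips. The action of $\Gamma$ on $\tilde X$ is free, proper and cocompact. We fix a distance on $X=\tilde X/\Gamma$.

\begin{theorem}[\cite{CKW}, Theorems 1.1 and 5.6]\label{ckw}
There is a $\Gamma$-equivariant family $(\sigma_q)_{q\in\tilde M}$ of finite measures on $\bound$, with full support and no atoms, such that $\frac{\dd\sigma_q}{\dd\sigma_o}(\eta)=e^{b(o)-b(q)}$ for $b$ centered at $\eta$. The geodesic flow on $T^1M$ has a unique measure of maximal entropy $\mu_{BM}$, which is mixing. It is carried by the set $\mathcal E$ of vectors whose lifted geodesic is the only one with its endpoints. The lift of $\mu=\chi_*\mu_{BM}$ to $\tilde X$ is proportional to $e^{a(o)+b(o)}\,\dd\sigma_o(x_-)\,\dd\sigma_o(x_+)\,\dd t$.
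\end{theorem}

The family $(\sigma_q)$ is unique up to a scalar \cite{Coornaert}. Following \cite{Burniol}, we attach to a horofunction $a$ the measure
\[
\dd m_a(\eta)=e^{b(o)-[a,b]}\,\dd\sigma_o(\eta),\qquad b\text{ centered at }\eta,
\]
on the complement of its center. These measures are $\Gamma$-equivariant, locally finite, nonatomic and fully supported. They depend continuously on $a$, and $m_{a-t}=e^tm_a$. By cocompactness, the $m_a$-mass on each side of $x_+$ is bounded below uniformly in $x=(a,b)$. Applying this to $g_{-t}x$ with $t\to+\infty$, we see that both masses are infinite.

We define $h_sx$ by keeping $a$ and moving $x_+$ through an arc of signed $m_a$-measure $s$. Similarly, $k_rx$ is obtained by keeping $b$ and moving $x_-$ through an arc of signed $m_b$-measure $r$. These are continuous flows commuting with $\Gamma$, and
\begin{equation}\label{commute}
g_th_s=h_{e^ts}g_t,\qquad g_tk_r=k_{e^{-t}r}g_t .
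\end{equation}
The lift of $\mu$ is the integral of the $m_a$ over a measure on the set of horofunctions, so $h_s$ preserves $\mu$. By symmetry, so does $k_r$.

For $x\in\tilde X$, the map $(u,\tau,r)\mapsto h_ug_\tau k_rx$ is a homeomorphism from $\R^3$ onto $\{y:y_-\neq x_+\}$. Indeed, $r$ determines the backward endpoint, $\tau$ the first horofunction, and $u$ the forward endpoint. In these \emph{coordinates}, the lift of $\mu$ is proportional to $e^{-\tau}\dd u\,\dd\tau\,\dd r$. The boxes
\[
B_\eps(x)=\{h_ug_\tau k_rx: |u|,|\tau|,|r|\le\eps\}
\]
project to a uniform basis of neighborhoods in $X$. We fix $\eps_0>0$ such that every $B_{\eps_0}(x)$ projects injectively. By \eqref{commute}, $h_s$ and $k_r$ then have no periodic orbit in $X$.

\subsection{The lag between two horocycles}

For arcs $I,J\subset\bound$, let $L(I\times J)$ be the Liouville measure of the set of oriented geodesics going from $I$ to $J$. By Crofton's formula, the measure of the geodesics crossing two opposite sides of a quadrilateral is proportional to the sum of the diagonals minus the sum of the other two sides. Sending the vertices to infinity and normalizing $L$ gives the classical identity \cite{Otal,CFF}
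\begin{equation}\label{cross}
L([\xi,\xi']\times[\eta,\eta'])=[a,b]+[a',b']-[a,b']-[a',b],
\end{equation}
where $\xi,\xi',\eta,\eta'$ are in cyclic order and $a,a',b,b'$ are centered at these points.

Let $I_x(r)$ be the arc swept by $(k_{r'}x)_-$ for $r'$ between $0$ and $r$. Let $J_x(s)$ be the arc swept by $(h_{s'}x)_+$ for $s'$ between $0$ and $s$. When they are disjoint, we put
\[
T_x(r,s)=L(I_x(r)\times J_x(s)).
\]
This function is continuous, nondecreasing in $|r|$ and $|s|$ in each quadrant, and positive when $rs\ne0$. By \eqref{commute},
\begin{equation}\label{scaling}
T_{g_tx}(e^{-t}r,e^ts)=T_x(r,s).
\end{equation}

\begin{lemma}\label{shear}
Let $x\in\tilde X$ and $x'=g_\tau k_rx$. Let $D$ be the largest open interval containing $0$ on which $(h_sx)_+\ne x'_-$. There are unique functions $\varphi(s),\tau_s,r_s$ on $D$ such that
\[
h_{\varphi(s)}x'=g_{\tau_s}k_{r_s}h_sx .
\]
They are continuous, $\varphi(0)=0$, and
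\[
\varphi'(s)=e^{\tau_s},\qquad \tau_s=\tau-\sgn(rs)\,T_x(r,s),\qquad \partial r_s/\partial r=e^{\tau_s-\tau}.
\]
In particular $\varphi$ is convex or concave, and $|\log(r_s/r)|\le T_x(r,s)$ if $r\neq0$.
\end{lemma}

\begin{proof}
Write $x=(a,b)$, $h_sx=(a,b_s)$ and $x'=(a',b+\tau)$. The point of the $h$-orbit of $x'$ with the same forward endpoint as $h_sx$ is $(a',b_s+\tau_s)$, where $\tau_s=[a,b_s]-[a',b_s]$. The value of $\tau_s-\tau$ is given by \eqref{cross}. Finally, $\varphi'(s)$ is the density of $m_{a'}$ with respect to $m_a$ at $(h_sx)_+$, and $\partial r_s/\partial r$ is the density of $m_{b_s}$ with respect to $m_b$ at $x'_-$.
\end{proof}

\begin{lemma}\label{bounds}
After decreasing $\eps_0$, there are $c,\kappa>0$ and a nondecreasing function $\varpi\le1/2$, tending to $0$ at $0$, such that for all $x$ and $|rs|\le\eps_0$ we have $s\in D$ and
\[
c|rs|^\kappa\le T_x(r,s)\le\varpi(|rs|).
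\]
\end{lemma}

\begin{proof}
By \eqref{scaling}, the disjointness of the arcs and the upper bound reduce to the case $|r|=|s|$, where they follow from cocompactness.

For the lower bound, put $\rho_0=\sqrt{\eps_0}$. We may assume that $|s|=\rho_0$ and $|r|=\rho_0e^{-n}$ with $n\ge0$. Take a vector $v$ such that $\chi(v)$ is the point of the $h$-orbit of $k_{r/2}x$ with forward endpoint $(h_{s/2}x)_+$. By cocompactness there is $\delta>0$, independent of the data, such that every vector $\delta$-close to $v$ has its forward endpoint in $J_x(s)$. For the same reason, every vector $\delta$-close to $g_{-n}v$ has its backward endpoint in $I_{g_{-n}x}(e^nr)=I_x(r)$. Since $\|Dg_{-n}\|\le Ce^{Cn}$, both conditions hold on a ball of radius $\delta e^{-Cn}/C$. The geodesics through this ball have Liouville measure at least a constant times $e^{-2Cn}$.
\end{proof}

The next lemma is the argument of Marcus and Coud\`ene \cite{Marcus,Coudene}, which is applied to the quotient in \cite{Burniol}. We recall it for completeness.

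\begin{lemma}\label{ue}
The flow $h_s$ on $X$ is uniquely ergodic, minimal and weakly mixing.
\end{lemma}

\begin{proof}
For $\psi\in C(X)$, the function $\psi_t(x)=\int_0^1\psi(g_th_sx)\,\dd s$ is the average of $\psi$ over the $h$-orbit segment of length $e^t$ starting at $g_tx$. By Lemmas \ref{shear} and \ref{bounds} and \eqref{commute}, the family $(\psi_t)_{t\ge0}$ is equicontinuous. By mixing of $g_t$, it converges weakly in $L^2(\mu)$ to $\int\psi\,\dd\mu$. Since $\mu$ has full support, the convergence is uniform. This gives unique ergodicity and minimality. The set of eigenvalues of $h_s$ is countable and invariant under multiplication by every $e^t$, so it is $\{0\}$.
\end{proof}

\section{Close returns of two horocycles}\label{returns}

Fix $\eps_1,c_1\in(0,1/10)$ with $5\eps_1\le\eps_0$, $2c_1\le\eps_0$ and $\varpi(c_1)\le\eps_1$. Put $\beta=1/(1+\kappa)$. For the integers $j$ such that $c_12^j\ge1$, let
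\[
E_j=\{(y,h_ug_\tau k_ry)\in X\times X:\ |u|,|\tau|\le\eps_1,\ 2^{-j-1}<|r|\le2^{-j}\}.
\]
The following estimate holds for every pair of orbits. The time change $\theta$ is only needed in Section \ref{classification}.

\begin{lemma}\label{window}
Let $\Omega$ be an interval of length at most $\ell=c_12^j$. Let $\theta:\Omega\to\R$ be a $C^1$ function such that $|\log\theta'|\le\eps_1$, and let $V$ be the oscillation of $\log\theta'$. Then for all $y,y'\in X$,
\[
\mathrm{Leb}\{s\in\Omega:(h_sy,h_{\theta(s)}y')\in E_j\}\le C\ell\,(2^{-j}+V)^\beta,
\]
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
We may assume that $0$ belongs to this set and that $\theta(0)=0$. Choose lifts with $y'=h_ug_\tau k_ry$ as in the definition of $E_j$. By Lemma \ref{shear}, for $s\in\Omega$,
\begin{equation}\label{position}
h_{\theta(s)}y'=h_{u+\theta(s)-\varphi(s)}\,g_{\tau_s}k_{r_s}h_sy,
\end{equation}
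with $|\tau_s|\le2\eps_1$, $|r|/2\le|r_s|\le2|r|$ and $|\theta(s)-\varphi(s)|\le4\eps_1\ell$.

Suppose that $s$ belongs to our set. This gives a second expression of the form \eqref{position}, a priori for another lift of $y'$. After applying $g_{-\log\ell}$, both expressions describe points of $B_{\eps_0}(g_{-\log\ell}h_sy)$. They therefore coincide, and
\begin{equation}\label{synchro}
|\theta(s)-\varphi(s)|\le2\eps_1 .
\end{equation}
Hence the function $f(s)=\varphi(s)-\theta'(0)s$ satisfies $|f|\le R:=1+2V\ell$ on our set.

As $f$ is convex or concave, $\{|f|\le R\}$ is a union of at most two intervals. Suppose that one of them has length $3l$. Each of its outer thirds contains a point where $|f'|\le2R/l$, so $\varphi'$ oscillates by at most $4R/l$ on the middle third $[s_0,s_0+l]$. On the other hand, $\tau_s$ oscillates there by
\[
T_{h_{s_0}y}(r_{s_0},l)\ge c\,(2^{-j-2}l)^\kappa .
\]
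Thus $(l/\ell)^{1+\kappa}\le CR2^{-j}\le C'(2^{-j}+V)$.
\end{proof}

\begin{corollary}\label{sparse}
Let $\omega$ be a probability measure on $X\times X$ invariant by $h_s\times h_s$. For small $\eps>0$, the set of pairs $(y,h_ug_\tau k_ry)$ with
\[
|u|,|\tau|\le\eps_1,\qquad |r|\le\eps,\qquad(\tau,r)\ne(0,0)
\]
has $\omega$-measure at most $C\eps^\beta$, where $C$ depends only on $M$.
\end{corollary}

\begin{proof}
Lemma \ref{window} with $\theta(s)=s$ and Fubini's theorem give $\omega(E_j)\le C2^{-\beta j}$. Summing over $j$ takes care of the pairs with $r\ne0$.

Consider the set of pairs with $r=0$ and $\tau\ne0$. For an orbit starting in this set, the proof of \eqref{synchro} works with any $\ell\ge1$. It shows that every return time $s$ satisfies $|s-e^\tau s|\le2\eps_1$. So the return times are bounded, and the set is null by Poincar\'e recurrence.
\end{proof}

\section{Regular scales along a typical geodesic}\label{scales}

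\begin{definition}
A number $r\ne0$ is \emph{$K$-regular} for $y\in X$ if there is $S>0$ with $|r|S\le\eps_0$ such that
\[
T_y(r,S)\le\frac KS,\qquad T_y(r,-S)\le\frac KS,\qquad T_y(r,S/2)\ge\frac1{KS}.
\]
An integer $j\ge1$ is \emph{$K$-bad} for $y$ if some $r$ with $2^{-j-1}\le|r|\le2^{-j}$ is not $K$-regular.
\end{definition}

Regularity means that the lag has no sharp corner at the time $S$ when it becomes of order one. The aim of this section is the following statement.

\begin{proposition}\label{regular}
For every $\delta>0$ there is $K$ such that, for $\mu$-almost every $y$, the set of $K$-bad integers has upper density at most $\delta$.
\end{proposition}

\subsection{The Liouville measure of a long tube}

Let $\curv$ be the curvature. Let $U\ge U^s$ be the unstable and stable solutions of the Riccati equation $U'+U^2+\curv=0$; they are bounded Borel functions on $T^1M$ \cite{Green}. Put
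\[
\Delta=U-U^s,\qquad \Lambda_v(t)=\int_{-t}^0U(g_{t'}v)\,\dd t'.
\]
By Ruelle's inequality \cite{Ruelle}, $\mu_{BM}$ has nonzero Lyapunov exponents $\pm\alpha$. The corresponding Oseledets lines are the Green lines \cite{FM}, so
\[
\int U\,\dd\mu_{BM}=-\int U^s\,\dd\mu_{BM}=\alpha>0 .
\]
Since $\Delta'=-(U+U^s)\Delta$, almost every $v$ satisfies $\Delta(v)>0$ and $\log\Delta(g_tv)=o(|t|)$. Consequently the function
\[
\Pi(v)=\frac1{\Delta(v)}+\int_0^\infty\left(\frac{\exp\int_0^tU^s(g_{t'}v)\,\dd t'}{\Delta(g_tv)}+\frac{e^{-\Lambda_v(t)}}{\Delta(g_{-t}v)}\right)\dd t
\]
is finite almost everywhere.

\begin{lemma}\label{tube}
Let $P\subset\mathcal E$ be a compact set on which $\Pi$ is bounded. There are $\eps\in(0,\eps_0)$ and $C>0$ with the following property. If $n\ge C$ and both $v$ and $g_{-n}v$ lie in $P$, then $y=\chi(v)$ satisfies
\[
C^{-1}e^{-\Lambda_v(n)}\le T_y(r,s)\le Ce^{-\Lambda_v(n)}\qquad\text{whenever } e^n|r|,\ |s|\in[\eps/10,\eps].
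\]
\end{lemma}

\begin{proof}
All constants may depend on $P$. We lift to $\tilde M$ and parametrize by $[0,n]$, with $n\geq1$, the geodesic segment from $g_{-n}v$ to $v$.

\emph{The linear equation.} The Jacobi equation $w''+\curv w=0$ has the positive solutions
\[
A(t)=\exp\Big(-\int_t^nU\Big),\qquad B(t)=\exp\Big(\int_0^tU^s\Big).
\]
Put $W=A+B$. Then $\int_0^nW/\Delta\le\Pi(v)+\Pi(g_{-n}v)\le C$. Since $\Delta$ and $(\log W)'$ are bounded, also $W\le C$.

The Wronskian $\Delta AB$ is constant. By the maximum principle, the Dirichlet Green function of $-\frac{\dd^2}{\dd t^2}-\curv$ on $[0,n]$ lies between $0$ and
\[
G(t,t')=\frac{A(\min(t,t'))\,B(\max(t,t'))}{\Delta AB}.
\]
As $A/B$ is increasing, we have $G(t,t')\Theta(t')\le\Theta(t)/\Delta(t')$ for $\Theta=A$ and $\Theta=B$, hence also for $\Theta=W$. Put $\|w\|_\Theta=\sup(|w|+|w'|)/\Theta$. Estimating $w'$ from $w$ and $w''$ on unit intervals, we obtain for $\Theta\in\{A,W\}$
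\begin{equation}\label{green}
w(0)=w(n)=0,\quad|w''+\curv w|\le W\Theta\quad\Longrightarrow\quad\|w\|_\Theta\le C .
\end{equation}
Moreover, the solution of the Jacobi equation with boundary values $w_0,w_n$ is bounded in absolute value by $|w_0|B+|w_n|A$.

\emph{The geodesic equation.} In Fermi coordinates along the segment, a nearby geodesic is the graph of a function $w(t)$ satisfying
\[
w''+\curv w=Q(t,w,w'),
\]
where $Q(t,0)=0$ and $|Q(t,p)-Q(t,p')|\le C(|p|+|p'|)|p-p'|$ for small $p,p'\in\R^2$. Let $\eps'$ be small and $|w_0|,|w_n|\le\eps'$. By \eqref{green} with $\Theta=W$, the contraction principle gives a solution with these boundary values and $\|w\|_W\le C\eps'$. There are no conjugate points, so it describes the only geodesic through the points with coordinates $(0,w_0)$ and $(n,w_n)$.

Let $z$ be the difference of two such solutions with the same $w_0$. Then
\[
|z''+\curv z|\le C\eps'\|z\|_A\,WA .
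\]
The solution of the Jacobi equation with the same boundary values as $z$ is
\[
z_0=z(n)\,\frac{A-A(0)B}{1-A(0)B(n)}.
\]
Its denominator is $1-\exp(-\int_0^n\Delta)$, which is bounded below because $\Delta(0)$ is. By \eqref{green} with $\Theta=A$, we get $\|z-z_0\|_A\le C\eps'\|z\|_A$, and hence $\|z-z_0\|_A\le C'\eps'|z(n)|$. Now $|z_0'(0)|$ is comparable to $|z(n)|A(0)\Delta(0)$, and $A(0)=e^{-\Lambda_v(n)}$. So, fixing $\eps'$ small enough,
\[
|z'(0)|\asymp e^{-\Lambda_v(n)}|z(n)| .
\]
On the transversal $t=0$, the Liouville measure is comparable to $\dd w\,\dd w'$. Therefore, for intervals $\Omega_0,\Omega_n\subset[-\eps',\eps']$,
\begin{equation}\label{tubemeasure}
L\{\text{geodesics with } w_0\in\Omega_0,\ w_n\in\Omega_n\}\asymp|\Omega_0|\,|\Omega_n|\,e^{-\Lambda_v(n)} .
\end{equation}

\emph{Passing to the endpoints.} For $v'$ in the lift of $P$, let $\Sigma_{v'}(\eps')$ be the geodesic segment of radius $\eps'$ perpendicular to $v'$ at its base point. Since $P$ is compact and contained in $\mathcal E$, there is $\eps>0$ such that every geodesic going from $I_{\chi(v')}(\pm\eps)$ to $J_{\chi(v')}(\pm\eps)$ crosses $\Sigma_{v'}(\eps')$. Otherwise a limit would give a second geodesic with the endpoints of a vector of $P$. We apply this with $v'=v$ and $v'=g_{-n}v$. Then \eqref{tubemeasure} gives the upper bound.

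For the lower bound, choose $\eps''<\eps'$ so that, for $v'$ in the lift of $P$, every geodesic backward asymptotic to $v'$ and crossing $\Sigma_{v'}(\eps'')$ ends in $J_{\chi(v')}(\eps/20)\cup J_{\chi(v')}(-\eps/20)$. If such a geodesic is not that of $v'$, it stays on one side of it and its forward endpoint differs from that of $v'$.

Now consider the solutions with $|w_0|\le\eps''$ and $\eps''/2\le|w_n|\le\eps''$. They stay at bounded distance from our segment. As $n\to\infty$, their limits seen from $v$ are therefore geodesics of the kind just described. By compactness, for $n$ large they end in $J_y(\eps/10)$ or in $J_y(-\eps/10)$, according to the sign of $w_n$. The symmetric statement holds for backward endpoints, seen from $g_{-n}v$, if $\eps''$ is small enough. Hence, whatever the signs of $r$ and $s$, there are intervals $\Omega_0,\Omega_n$ of length $\eps''/2$ whose geodesics go from $I_y(r)$ to $J_y(s)$. We conclude by \eqref{tubemeasure}.
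\end{proof}

\subsection{Density of the regular scales}

\begin{proof}[Proof of Proposition \ref{regular}]
Choose $P$ as in Lemma \ref{tube}, with $\mu_{BM}(P)>1-\delta/2$ and such that $\Lambda_v(t)/t\to\alpha$ uniformly on $P$. Let $v$ be typical for Birkhoff's theorem, and put
\[
y=\chi(v),\qquad\Lambda=\Lambda_v,\qquad\mathcal T=\{t\ge0:g_{-t}v\in P\},\qquad f(t)=t+\Lambda(t).
\]
Let $H>0$, to be chosen later. Suppose that $t,n\in\mathcal T$, that $n-t\ge C$ and that $|f(t)-\Lambda(n)|\le H+1$. By \eqref{scaling} and Lemma \ref{tube} at $g_{-t}v$,
\[
e^tT_y(r,s)\asymp e^{f(t)-\Lambda(n)}\qquad\text{for } e^n|r|,\ e^{-t}|s|\in[\eps/10,\eps].
\]
Taking $S=\eps e^t$, we see that all these $r$ are $K$-regular, with $K$ depending only on $P$ and $H$. We call $n\in\mathcal T$ \emph{good} if such a $t$ exists. Since $f(t)\sim(1+\alpha)t$ and $\Lambda(n)\sim\alpha n$, the condition $n-t\ge C$ follows from the other ones when $n$ is large.

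Let $Z_H$ be the set of positive numbers at distance more than $H$ from $f(\mathcal T)$. The function $f$ is Lipschitz, say with constant $C_1$, and takes all positive values. So $Z_H$ is contained in the image by $f$ of $\{t:d(t,\mathcal T)>H/C_1\}$. By Birkhoff's theorem, the upper density of $Z_H$ is bounded by a quantity independent of $v$ which tends to $0$ as $H\to\infty$.

If a large $n\in\mathcal T$ is not good, then $\Lambda(n)$ lies in an interval $[i,i+1]\subset Z_H$ with $i$ an integer. By the uniform convergence on $P$, the times $n\in\mathcal T$ with $\Lambda(n)\in[i,i+1]$ form a set of diameter at most a constant $C_P$. Thus the times in $\mathcal T\cap[0,R]$ which are not good have measure at most
\[
C_P\,\mathrm{Leb}(Z_H\cap[0,2\alpha R])+O(1).
\]
For $H$ large, the good times therefore have lower density at least $1-\delta$. Finally, if $j$ is $K$-bad, then no $n$ with $2^{-j}\le\eps e^{-n}<2^{-j+1}$ is good. These intervals of times are disjoint and of equal length, so the $K$-bad integers have upper density at most $\delta$.
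\end{proof}

\section{Joinings with an arbitrary flow}\label{fibers}

Let $f_s$ be a continuous flow on a compact metric space $Y$, with an ergodic probability measure $\nu$. A \emph{joining} is an invariant measure $\lambda$ of $f_s\times h_s$ on $Y\times X$ with marginals $\nu$ and $\mu$. We write $\lambda=\int\delta_z\times\lambda_z\,\dd\nu(z)$.

\begin{theorem}\label{finite}
Let $\lambda\ne\nu\times\mu$ be an ergodic joining. Then $(\mathrm{id}\times h_u)_*\lambda\ne\lambda$ for all $u\ne0$. Moreover, there is $N$ such that almost every $\lambda_z$ is equidistributed on a set $\Psi(z)$ of $N$ points.
\end{theorem}

\begin{proof}
If $\mathrm{id}\times h_u$ preserves $\lambda$, then almost every $\lambda_z$ is $h_u$-invariant. The average $\mu$ of these measures is ergodic for $h_u$ when $u\ne0$, by weak mixing. So $\lambda_z=\mu$, which is excluded.

The function $\lambda_z(\{y\})$ is invariant, hence constant. If it is positive, we are done. We assume that almost every $\lambda_z$ is nonatomic and seek a contradiction.

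Fix $\delta<\beta/10$ and let $K$ be given by Proposition \ref{regular}. By Egorov's theorem, there is a compact set $G\subset Y\times X$ of positive measure with two properties:
\begin{itemize}
\item the forward and backward Birkhoff averages of each continuous function converge uniformly on $G$ to its $\lambda$-integral;
\item for all large $n$ and all $(z,y)\in G$, at most $2\delta n$ of the integers $j\le n$ are $K$-bad for $y$.
\end{itemize}

\emph{Claim.} There is $\eps\in(0,\eps_1)$ such that, if $(z,y)$ and $(z,y')$ are distinct points of $G$ and $y'=h_ug_\tau k_ry$ with $|u|,|\tau|,|r|\le\eps$, then $r$ is nonzero and is not $K$-regular for $y$.

The case $\tau=r=0$ is impossible, because $(z,y)$ and $(z,h_uy)$ would both be generic for $\lambda$ with $u\neq0$. Suppose that there is a sequence of other counterexamples with $(u,\tau,r)\to0$. We omit its index. Lemma \ref{shear} gives
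\begin{equation}\label{lag}
h_sy'=h_{F(s)}g_{\tau_s}k_{r_s}h_sy,\qquad F(s)=u+s-\varphi(s).
\end{equation}
We choose $S'\to\infty$ such that $|\tau_s|\le C/S'$ on $[-S',S']$ and $\max_{[-S',S']}|F-u|\ge c$, with $c,C>0$ depending only on $K$.

If $r=0$, take $S'=1/|\tau|$. If $r$ is $K$-regular, the corresponding $S$ tends to infinity, since $1/(KS)\le\varpi(|r|S)$. When $|\tau|S\ge2K$, take $S'=2K/|\tau|\le S$; then $|\tau_s-\tau|\le|\tau|/2$ on $[-S',S']$, and both properties follow. When $|\tau|S<2K$, take $S'=S$; then $|\tau_s|\le3K/S$ and
\[
|F(S)+F(-S)-2u|=\int_0^S|e^{\tau_s}-e^{\tau_{-s}}|\,\dd s\ge\frac S4\,T_y(r,S/2)\ge\frac1{4K}.
\]

Along a subsequence, the uniformly Lipschitz functions $F(S'\cdot)$ converge on $[-1,1]$ to a continuous function $F_\infty$ which is not identically zero. Also, $\tau_s$ and $r_s$ tend to $0$ uniformly on $[-S',S']$. Let $\psi\in C(Y\times X)$, and let $\Omega$ be a subinterval of $[-1,1]$. We average $\psi(f_sz,h_sy')$ over $S'\Omega$. Using \eqref{lag} and the uniform genericity of both points, we get
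\[
\int\psi\,\dd\lambda=\frac1{|\Omega|}\int_\Omega\int\psi\circ(\mathrm{id}\times h_{F_\infty(t)})\,\dd\lambda\,\dd t .
\]
Hence $\mathrm{id}\times h_{F_\infty(t)}$ preserves $\lambda$ for all $t$. This contradiction proves the claim.

We now shrink $G$, keeping $\lambda(G)>0$, so that its projection to $X$ lies in a very small box. Let $\zeta(y)$ be the $r$-coordinate of $y$ with respect to the center of this box. We can arrange that any two points $y,y'$ of the box satisfy $y'=h_ug_\tau k_ry$ with $|u|,|\tau|,|r|\le\eps$, and with $|r|$ within a factor $2$ of $|\zeta(y)-\zeta(y')|$.

Fix $z$ and a large $n$. Suppose that $\mathcal Z_z=\{\zeta(y):(z,y)\in G\}$ contains a $2^{-n}$-separated set with $2^l$ points. Cut the convex hull of this set at its midpoint, keep a half containing at least half of the points, and repeat. We obtain a point $\zeta_*$ of the set, points $\zeta_1,\dots,\zeta_l$ and successive diameters $d_1,\dots,d_l$ with
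\[
d_i/2\le|\zeta_*-\zeta_i|\le d_i,\qquad d_{i+1}\le d_i/2 .
\]
Write $\zeta_*=\zeta(y_*)$ with $(z,y_*)\in G$. By the claim, each $\zeta_i$ produces an integer $j\le n$ which is $K$-bad for $y_*$. Each $j$ arises at most five times. Hence $l\le10\delta n$, and $\mathcal Z_z$ is covered by $2^{10\delta n+1}$ intervals of length $2^{1-n}$.

The measure $\omega=\int\lambda_z\times\lambda_z\,\dd\nu(z)$ on $X\times X$ is invariant by $h_s\times h_s$, and it does not charge the diagonal. By the Cauchy--Schwarz inequality, the pairs $(y,y')$ with $(z,y),(z,y')\in G$ and $|r|\le2^{2-n}$ contribute at least $\lambda(G)^22^{-10\delta n-1}$ to its mass. By the claim, those outside the diagonal have $r\ne0$. So Corollary \ref{sparse} bounds this mass by $C2^{-\beta n}$. Since $10\delta<\beta$, this is absurd for large $n$.
\end{proof}

Joinings with finite fibers are isolated, up to translation along the flow.

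\begin{lemma}\label{isolated}
For each $N$ there is $\eps>0$ with the following property. Let $\lambda,\lambda'$ be ergodic joinings whose fibers $\Psi(z),\Psi'(z)$ have $N$ points. If these fibers are at Hausdorff distance at most $\eps$ on a set of measure $1/2$, then $\lambda'=(\mathrm{id}\times h_u)_*\lambda$ for some $u$.
\end{lemma}

\begin{proof}
The invariant measure $\int\lambda_z\times\lambda'_z\,\dd\nu(z)$ gives mass at least $1/(2N)$ to the pairs at distance at most $\eps$. If $\eps$ is small, Corollary \ref{sparse} shows that it charges the set of pairs $(y,h_uy)$. So some $(z,y)$ is generic for $\lambda$ while $(z,h_uy)$ is generic for $\lambda'$.
\end{proof}

\section{Classification of the invariant measures}\label{classification}

Until Subsection \ref{conclusion}, $\lambda\ne\mu_1\times\mu_2$ is an ergodic invariant measure of $\hat h_s=h_s\times h_s$ on $X_1\times X_2$. By Lemma \ref{ue} it is a joining. By Theorem \ref{finite}, its fibers $\Psi(x)\subset X_2$ have $N$ points. We write $\hat g_t=g_t\times g_t$.

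\subsection{Invariance by the geodesic flow}

\begin{lemma}\label{geodesic}
There is a unique $u\in\R$ such that $(\mathrm{id}\times h_{-u})_*\lambda$ is invariant by $\hat g_t$.
\end{lemma}

\begin{proof}
The ergodic joining $(\hat g_t)_*\lambda$ has fibers $g_t\Psi(g_{-t}x)$. By Lusin's theorem, they converge in measure to $\Psi(x)$ as $t\to0$, so Lemma \ref{isolated} applies for small $t$.

Let the affine group $\{h_ug_t\}$ act on $X_1\times X_2$ by $g_t\times h_ug_t$. We have just seen that the stabilizer of $\lambda$ contains an element above each small $t$, hence above each $t$. By Theorem \ref{finite}, it meets the commutator subgroup $\{h_u\}$ trivially, so it is abelian. An element above $t\ne0$ is conjugate to $g_t$ by a unique $h_u$, and the centralizer of $g_t$ is $\{g_{t'}\}_{t'\in\R}$. The lemma follows.
\end{proof}

From now on we assume that $\lambda$ is invariant by $\hat g_t$. As usual, we choose $\Psi$ so that it commutes with $g_t$ and $h_s$ on a Borel set of full measure invariant by both flows. By \eqref{commute} and Mautner's lemma, a $\hat g_t$-invariant function is $\hat h_s$-invariant. So $\lambda$ is ergodic for $\hat g_t$.

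\subsection{Invariance by the stable flow}

\begin{lemma}\label{partner}
For every $r>0$ and $\lambda$-almost every $(x,y)$, there is $\rho>0$ such that $k_\rho y\in\Psi(k_rx)$.
\end{lemma}

\begin{proof}
Let $\eps_1,c_1,\beta$ be the constants of $M_2$. First let $r$ be small. Choose $(x,y)$ at random according to $\lambda$, and $s$ uniformly in $[0,1]$. Apply Lemma \ref{shear} to $x$ and $x'=k_rx$. We have $|\tau_s|\le\eps_1/2$, and
\[
w=h_sx\qquad\text{and}\qquad w'=k_{r_s}w=g_{-\tau_s}h_{\varphi(s)}x'
\]
satisfy $d(g_tw,g_tw')\to0$ uniformly as $t\to+\infty$.

Let $\mathcal C$ be a compact set of measure $1-\delta$ on which $\Psi$ is continuous and equivariant. Then $\Psi$ is uniformly continuous on $g_{[-1,1]}\mathcal C$. The points $x$ and $x'$ have law $\mu_1$, and $1/2\le\varphi'\le2$. So $g_tw$ and $g_th_{\varphi(s)}x'$ both lie in $\mathcal C$ with probability at least $1-5\delta$. Hence the distance between $\Psi(g_tw)$ and $\Psi(g_tw')$ tends to $0$ in probability. Thus, given a small $\eps>0$, for large $t$ there is, with probability at least $1-\eps$, a point $y'\in\Psi(x')$ such that
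\begin{equation}\label{match}
g_tg_{-\tau_s}h_{\varphi(s)}y'=h_ug_{\tau'}k_\rho\,g_th_sy,\qquad|u|,|\tau'|,|\rho|\le\eps .
\end{equation}

Fix $x,y,y'$ and $R\ge1$. If \eqref{match} holds with $2^{-j-1}<|\rho|\le2^{-j}$, then
\[
(h_{s'}g_ty,\ h_{\theta(s')}g_ty')\in E_j,\qquad\text{where } s'=e^ts,\quad\theta(s')=e^t\varphi(e^{-t}s').
\]
When $2^{-j}\ge Re^{-t}$, divide $[0,e^t]$ into $\lceil e^t/(c_12^j)\rceil$ equal intervals. The function $\log\theta'$ is monotone, so its oscillations on these intervals add up to at most $1$. By Lemma \ref{window} and concavity, the corresponding $s\in[0,1]$ have measure at most $C(2^{-j}+2^je^{-t})^\beta$. Summing over $j$ and $y'$, we find that \eqref{match} holds with $|\rho|>Re^{-t}$ with probability at most $CN(\eps^\beta+R^{-\beta})$.

In the remaining case we apply $g_{-t}$ to \eqref{match} and get
\[
g_{-\tau_s}h_{\varphi(s)}y'=h_{e^{-t}u}g_{\tau'}k_{e^t\rho}h_sy,\qquad|e^t\rho|\le R .
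\]
Let $\eps\to0$ and $t\to\infty$ along a sequence. With probability at least $1-CNR^{-\beta}$ this case occurs infinitely often, and we can pass to the limit because $\Psi(x')$ is finite. Letting $R\to\infty$, we conclude that almost surely there are $y'\in\Psi(x')$ and $\rho_s\in\R$ with
\begin{equation}\label{exact}
h_{\varphi(s)}y'=g_{\tau_s}k_{\rho_s}h_sy .
\end{equation}

We next show that $\rho_s>0$. Fix $(x,y)$ and a lift of $y$. The points of $\Psi(x')$ have countably many lifts. So almost every $s$ is a limit of parameters $s'\ne s$ for which \eqref{exact} holds in $\tilde X_2$ with the same lift of $y'$ as for $s$. Lemma \ref{shear} at $h_sx$ shows that $\tau_{s'}-\tau_s$ is nonzero and has the sign of $s-s'$. The same lemma at $h_sy$ shows that it has the sign of $\rho_s(s-s')$. Thus $\rho_s>0$.

We have proved that, for small $r$, the conclusion of the lemma holds almost surely at the point $\hat h_s(x,y)$ with the parameter $r_s$. For fixed $x$ and $s$, the map $r\mapsto r_s$ fixes $0$ and has derivative in $[1/2,2]$. By Fubini's theorem and the invariance of $\lambda$, the conclusion holds for almost every small $r$ and almost every $(x,y)$. Applying $\hat g_t$ extends it to every $r>0$.
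\end{proof}

\begin{lemma}\label{stable}
There is $c>0$ such that $\lambda$ is invariant by $\hat k_r=k_r\times k_{cr}$ for all $r$.
\end{lemma}

\begin{proof}
Almost surely, no two points of $\Psi(x)$ lie on the same $k$-orbit. Otherwise the least distance between points of $\Psi(g_tx)$ would tend to $0$, contrary to recurrence. So the number $\rho=\rho(z,r)$ of Lemma \ref{partner}, where $z=(x,y)$, is unique. For the same reason, $z\mapsto(k_rx,k_{\rho(z,r)}y)$ is bijective on fibers, and it therefore preserves $\lambda$.

Put $f=\rho(\cdot,1)$. By uniqueness, $\rho(\cdot,n)$ is the $n$-th Birkhoff sum of $f$ for this map with $r=1$, and
\[
\rho(z,r)=r\,f(\hat g_{\log r}z).
\]
Since $f>0$, the ergodic theorem shows that $f\circ\hat g_{\log n}$ converges almost everywhere. The limit is finite, because these functions all have the same law. For each integer $m\ge1$, the difference $f\circ\hat g_{\log mn}-f\circ\hat g_{\log n}$ thus tends to $0$ in measure. Its law does not depend on $n$, so $f\circ\hat g_{\log m}=f$. The numbers $\log m$ generate a dense subgroup of $\R$. Hence $f$ is $\hat g_t$-invariant, and equal to a constant $c$.
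\end{proof}

\subsection{The common finite cover}

\begin{proposition}\label{cover}
The measure $\lambda$ is a block measure.
\end{proposition}

\begin{proof}
By Lemma \ref{stable} and Fubini's theorem, for almost every $x$ and Lebesgue almost every $(u,\tau,r)$,
\[
\Psi(h_ug_\tau k_rx)=h_ug_\tau k_{cr}\Psi(x).
\]
In these coordinates $\mu_1$ is equivalent to the Lebesgue measure. So $\Psi$ agrees almost everywhere with a continuous map from $X_1$ to the $N$-th symmetric power of $X_2$, which is then equivariant everywhere. The set where this map has a multiple point is closed, proper and $h_s$-invariant, hence empty.

Therefore the support $Z$ of $\lambda$ is an $N$-sheeted covering of $X_1$, and $\lambda$ is the normalized lift of $\mu_1$. By ergodicity $Z$ is connected. It is locally parametrized by $\hat h_u\hat g_\tau\hat k_rz$, so it is also a finite covering of $X_2$. Let $\tilde Z$ be a component of its preimage in $\tilde X_1\times\tilde X_2$. It covers both factors, and we must show that these coverings have degree one.

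To $z=(x,y)\in\tilde Z$ we associate two homeomorphisms $p_z,q_z:\bound_1\to\bound_2$. Both send $x_\pm$ to $y_\pm$, and
\[
p_z((h_sx)_+)=(h_sy)_+,\qquad q_z((k_rx)_-)=(k_{cr}y)_- .
\]
The first is constant along the orbits of $\hat g$ and $\hat h$, and the second along those of $\hat g$ and $\hat k$.

Let $r\ne0$ and $z'=\hat k_rz=(x',y')$, and apply Lemma \ref{shear} to $x$ and $x'$. The paths $\hat h_{\varphi(s)}z'$ and $\hat g_{\tau_s}\hat k_{r_s}\hat h_sz$, $s\in D$, have the same projection to $\tilde X_1$ and agree at $s=0$. So they coincide, and
\[
(h_{\varphi(s)}y')_+=(h_sy)_+ .
\]
Let $s$ tend to the finite end of $D$. Then $(h_sx)_+\to x'_-$ and $|\varphi(s)|\to\infty$, whence $p_z(x'_-)=y'_-=q_z(x'_-)$. As $r$ is arbitrary, $p_z=q_z$.

Thus $p_z$ is invariant by the three flows, and equals a fixed homeomorphism $p$. For $(x,y)\in\tilde Z$, the endpoints of $y$ are $p(x_\pm)$. If $a_1,a_2$ are the first horofunctions of $x,y$, then $p_*m_{a_1}=m_{a_2}$, which determines $a_2$. So $x$ determines $y$, and symmetrically. Hence $\tilde Z$ is the graph of a homeomorphism $\Phi$ commuting with $g_t$ and $h_s$. Its stabilizer in $\Gamma_1\times\Gamma_2$ projects injectively to each $\Gamma_i$, since the actions are free. The images have finite index because the coverings $Z\to X_i$ are finite.
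\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{A}]
The case $n=1$ is Lemma \ref{ue}. The case $n=2$ follows from Lemma \ref{geodesic} and Proposition \ref{cover}. Let $n\ge3$ and argue by induction. The projection $\nu$ of $\lambda$ to the first $n-1$ factors is a product of $m$ block measures.

Suppose that $m<n-1$. Each block measure is a factor of the horocyclic flow of a finite cover of one of the surfaces. We lift $\lambda$ to an ergodic invariant measure on the product of these $m$ flows with $X_n$, and apply the induction hypothesis to it. Pushing the resulting blocks forward, and passing to subgroups of finite index, gives the result for $\lambda$.

We may thus assume that $\nu=\mu_1\times\dots\times\mu_{n-1}$ and that $\lambda\ne\nu\times\mu_n$. By Theorem \ref{finite}, $\lambda$ has finite fibers over $\nu$. Consider the closed subgroup of the $(s_1,\dots,s_n)\in\R^n$ such that $h_{s_1}\times\dots\times h_{s_n}$ preserves $\lambda$. It meets the last axis trivially. By Lusin's theorem and Lemma \ref{isolated}, it projects onto $\R^{n-1}$. It is therefore a hyperplane $s_n=\sum_{i<n}\alpha_is_i$, with $\sum\alpha_i=1$. We may assume that $\alpha_1>0$.

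Disintegrate $\lambda$ over $w=(x_2,\dots,x_{n-1})$. The conditional measures on $X_1\times X_n$ are invariant by $h_s\times h_{\alpha_1s}$ and have finite fibers over $X_1$. After applying $\mathrm{id}\times g_{-\log\alpha_1}$, each of them becomes a finite convex combination of ergodic joinings different from the product. Let $u(w)$ be the largest of the numbers attached to these joinings by Lemma \ref{geodesic}. Moving the coordinate $x_i$ of $w$ by $h_s$ adds $\alpha_is/\alpha_1$ to $u(w)$. By Poincar\'e recurrence, $\alpha_i=0$ for $2\le i<n$.

So $\lambda$ is invariant by $h_s$ acting on any one of the coordinates $2,\dots,n-1$. By unique ergodicity, it is the product of $\mu_2,\dots,\mu_{n-1}$ with an ergodic measure on $X_1\times X_n$. The case $n=2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The graph of an isomorphism carries an ergodic joining, for which both coverings in Proposition \ref{cover} have degree one. So $\Phi$ conjugates $\Gamma_1$ to $\Gamma_2$ and descends to $X_1$. An element $\gamma\ne1$ translates the $g$-orbit joining its fixed points by the length of its closed geodesics. Hence conjugation by $\Phi$ preserves the marked length spectrum. In the same way, flows which are not disjoint yield finite covers with the same marked length spectrum. The identification of the fundamental groups preserves the orientation, because the boundary map $p$ does.

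Two metrics on a closed surface with the same marked length spectrum, one of nonpositive curvature and the other without conjugate points, are isometric by a map homotopic to the identity \cite{CFF}. This gives the required isometries. Conversely, an orientation preserving isometry between finite covers sends one Patterson--Sullivan family to a multiple of the other. After composing with a suitable $g_t$, it gives a homeomorphism $\Phi$ commuting with both flows. This yields a block measure, and an isomorphism when the covers are trivial.
\end{proof}

\section{Orbits which do not equidistribute}\label{nongeneric}

We now assume that the curvature vanishes along the geodesic of a vector $v$. We first show that the Liouville measure concentrates near this geodesic.

\begin{lemma}\label{corner}
For every $\eps\in(0,1)$ there are $p\in\tilde X$ and $r\ne0$, with $|r|$ arbitrarily small, such that
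\[
T_p(r,\eps)+T_p(r,-\eps)\ge(1-\eps)\big(T_p(r,2)+T_p(r,-2)\big).
\]
\end{lemma}

\begin{proof}
Along the orbit of $v$ we have $\|Dg_t\|\le C(1+|t|)$. So for any $\delta>0$ there is $t_0>0$ such that $\|Dg_{-t_0}\|\le e^{\delta t_0}$ on a uniform neighborhood of this orbit. It follows that the vectors whose orbit stays within a fixed small distance of that of $v$ during $[-n,0]$ contain a ball of radius $e^{-o(n)}$.

Let $y=\chi(v)$ and $\rho_0=\sqrt{\eps_0}$. The geodesics of these vectors go from $I_y(\pm\rho_0e^{-n})$ to $J_y(\pm\rho_0)$. For one of the choices $r_n=\pm\rho_0e^{-n}$, the function
\[
Q_n(t)=T_y(r_n,\rho_0e^t)+T_y(r_n,-\rho_0e^t)
\]
therefore satisfies $Q_n(0)\ge e^{-o(n)}$. It is nondecreasing and at most $1$ on $[0,n]$. Put $m=\log(2/\eps)$. For large $n$, there must be $t\in[m,n/2]$ with $Q_n(t-m)\ge(1-\eps)Q_n(t)$. Define $t'$ by $\rho_0e^{t+t'}=2$, and take $p=g_{t'}y$ and $r=e^{-t'}r_n$. Then $|r|\le\eps_0e^{-n/2}$, and the inequality follows from \eqref{scaling}.
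\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For an integer $l\ge1$, let $O_l$ be the set of pairs whose orbit spends more than half of some interval $[0,R]$, with $R>l$, at distance less than $1/l$ from the diagonal. It is open. We show that it is dense.

Let $x_0\in X$ and let $\mathcal V\subset X$ be open and nonempty. By minimality there are $u_-<0<u_+$ with $h_{u_\pm}x_0\in\mathcal V$. Take a small $\eps$, and $p,r$ as in Lemma \ref{corner}, with $|r|$ so small that $q=T_p(r,2)+T_p(r,-2)\le\eps$. Let $u$ be the one of $u_\pm$ which has the sign of $r$.

Put $p'=g_\tau k_rp$, with $\tau$ chosen so that $\tau_2=0$ in Lemma \ref{shear}. Then $|\tau_s|\le q$ on $[-2,2]$, $|\tau_s|\le\eps q$ on $[\eps,2]$, and $|\tau_s-\sgn(r)q|\le\eps q$ on $[-2,-\eps]$. So $F(s)=s-\varphi(s)$ satisfies
\[
F(s)=O(\eps q)\quad\text{on }[0,2],\qquad F(-s_0)=\sgn(r)\,q+O(\eps q)\quad\text{for }s_0\in[1,1+\eps].
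\]
Put $R=|u|/q$, $x=g_{\log R}h_{-s_0}p$ and $x'=g_{\log R}h_{-s_0}p'$. For $s\in[-s_0,2]$,
\[
h_{R(s+s_0)}x'=h_{RF(s)}\,g_{\tau_s}\,k_{r_s/R}\,h_{R(s+s_0)}x .
\]
As $s_0$ varies, $x$ describes an orbit segment of length $\eps R$, and $R\to\infty$ as $r\to0$. By minimality we can choose $r$, and then $s_0$, so that $x$ is $\eps$-close to $x_0$ in $X$.

When $\eps\to0$, the case $s=-s_0$ shows that $(x,x')$ is arbitrarily close to $(x_0,h_ux_0)$. The case $s\in[0,2]$ shows that its orbit is arbitrarily close to the diagonal during a proportion $2/(2+s_0)>1/2$ of the interval $[0,(2+s_0)R]$. Hence $O_l$ is dense.

The empirical measures of a point of $\bigcap_lO_l$ accumulate at a measure giving mass at least $1/2$ to the diagonal. On the other hand, $\mu\times\mu$ is ergodic and has full support. So the points whose empirical measures accumulate at $\mu\times\mu$ form a dense $G_\delta$ set. The intersection of these two residual sets has the required property.
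\end{proof}

\end{document}
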